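\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}

\title[The sharp gap for higher differentiability]{The sharp gap for higher differentiability in $(p,q)$-elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far apart $p$ and $q$ can be if all minimizers of autonomous convex vectorial integrals with $(p,q)$-growth are to be higher differentiable. For $p=2$ the threshold is $q=1+n^2/(n-2)^2$ in every dimension $n\ge3$. For $n\ge10$ we find the threshold for every $p\ge2$. For bounded solutions the dimension-free gap $2$ is enlarged to $q-p<4-12/(q+2)$, which is optimal if $p$ is an integer or $p\ge7$. The regularity results extend to a class of non-variational systems.
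\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the second derivatives of solutions $u:\Omega\to\R^N$ of
\begin{equation}\label{sys}
\dv A(Du)=0\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is bounded and open, and $A:\R^{N\times n}\to\R^{N\times n}$ is locally Lipschitz with $A(0)=0$. Put $\jp\xi=(1+|\xi|^2)^{1/2}$. We assume throughout that $2\le p<q<\infty$ and that, for some $\nu,L>0$, almost every $\xi$ and every $\lambda$,
\begin{gather}
\nu\jp\xi^{p-2}|\lambda|^2\le DA(\xi)\lambda\cdot\lambda,\qquad |DA(\xi)|\le L\jp\xi^{q-2},\label{pq}\\
|DA(\xi)-DA(\xi)^T|\le L\jp\xi^{p-2}.\label{skew}
\end{gather}
The main case is the variational one, in which \eqref{skew} is automatic. We call $F\in C^{1,1}_{\rm loc}(\R^{N\times n})$ a \emph{$(p,q)$-integrand} if $A=DF$ satisfies \eqref{pq}. Subtracting an affine function, we may suppose that $F$ and $DF$ vanish at $0$. A \emph{local minimizer} is a map $u\in W^{1,1}_{\rm loc}(\Omega;\R^N)$ with $F(Du)\in L^1_{\rm loc}$ such that $\int_{\Omega'}F(Du)\le\int_{\Omega'}F(Du+D\varphi)$ whenever $\varphi\in W^{1,1}$ is supported in an open set $\Omega'\Subset\Omega$.

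We ask for which $p$ and $q$ one always has
\begin{equation}\label{HD}
V(Du)\in W^{1,2}_{\rm loc}(\Omega),\qquad V(\xi):=\jp\xi^{\frac{p-2}2}\xi .
\end{equation}
For $p=2$ this means $u\in W^{2,2}_{\rm loc}$. To state our first result, set
\[
\Gamma:=\begin{cases}\frac12(n-3)q&\text{if }(n-5)q\ge2(n-3),\\[2pt]
\big(\sqrt{(n-1)(q-1)}-\sqrt{q-2}\,\big)^2&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{T1}
Let $u$ be a local minimizer for a $(p,q)$-integrand $F$, or a weak solution of \eqref{sys} in $W^{1,q}_{\rm loc}$ with $A$ satisfying \eqref{pq} and \eqref{skew}. Then \eqref{HD} holds in each of the following cases:
\begin{itemize}
\item[i)] the exponents satisfy
\begin{equation}\label{gap}
(n-2)^2(q-1)<n^2(p-1)\qquad\text{and}\qquad(q-p)\Gamma<p(q+p-2);
\end{equation}
\item[ii)] $u$ is locally bounded and
\begin{equation}\label{gapb}
q(q-p)<2(q+p-2),\qquad\text{that is,}\qquad q<p+4-\frac{12}{q+2}.
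\end{equation}
\end{itemize}
For $\Omega'\Subset\Omega''\Subset\Omega$, the norm $\|DV(Du)\|_{L^2(\Omega')}$ is bounded in terms of $n,N,p,q,\nu,L,\Omega',\Omega''$ and one further quantity. In case {\rm i)} this is $\int_{\Omega''}F(Du)$ for minimizers and $\int_{\Omega''}|Du|^p$ for solutions. In case {\rm ii)} it is $\|u\|_{L^\infty(\Omega'')}$.
\end{theorem}

Condition \eqref{gap} is void for $n=2$. Since the estimate does not involve the $W^{1,q}$ norm, it yields regular solutions of the Dirichlet problem.

\begin{theorem}\label{T2}
Let $A$ satisfy \eqref{pq} and \eqref{skew}, and let $u_0\in W^{1,q}(\Omega;\R^N)$. Assume either \eqref{gap}, or \eqref{gapb} together with $u_0\in L^\infty$ and $\sum_iA_i^\alpha(\xi)\xi_i^\alpha\ge0$ for all $\xi$ and $\alpha$. Then \eqref{sys} has a distributional solution $u\in u_0+W^{1,p}_0(\Omega;\R^N)$ which satisfies $A(Du)\in L^{q'}(\Omega)$ and \eqref{HD}.
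\end{theorem}

The next result goes in the opposite direction.

\begin{theorem}\label{T3}
Let $n\ge3$ and suppose that
\begin{equation}\label{bad}
(n-2)^2(q-1)>n^2(p-1)\qquad\text{or}\qquad(n-3)q(q-p)>2p(q+p-2).
\end{equation}
Then there are $N$, a $(p,q)$-integrand $F$ and a local minimizer $u\in W^{1,p}(\Omega;\R^N)$ on a cylinder $\Omega\subset\R^n$ for which \eqref{HD} fails. If $q(q-p)>2(q+p-2)$ and $p+3\le n<q+1$, there is such an example with $u$ bounded.
\end{theorem}

Let $q_1=1+(p-1)n^2/(n-2)^2$, let $q_2>p$ solve $(n-3)q(q-p)=2p(q+p-2)$, with $q_2=\infty$ for $n=3$, and put $q^*=\min\{q_1,q_2\}$.

\begin{corollary}\label{C}
{\rm i)} Suppose that $p=2$ and $n\ge3$, or $p\ge2$ and $n\ge10$, or $p\ge4$ and $n\ge6$. If $q<q^*$, then \eqref{HD} holds for all $N$, all $(p,q)$-integrands and all local minimizers. If $q>q^*$, this is false.

{\rm ii)} If $p\ge2$ is an integer or $p\ge7$, then \eqref{gapb} is, up to the case of equality, the optimal dimension-free condition for bounded minimizers.
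\end{corollary}

For instance, when $n=3$ and $p=2$, minimizers lie in $W^{2,2}_{\rm loc}$ if $q<10$ and need not if $q>10$. We do not decide the cases of equality. For $n\le9$ and some $p>2$ an interval of exponents remains between \eqref{gap} and \eqref{bad}. The number $N$ in the examples is large.

The theory of $(p,q)$-growth goes back to Marcellini \cite{Mar}. His examples and those of Giaquinta \cite{Gia} show that minimizers can be unbounded when $\frac1p-\frac1q>\frac1{n-1}$. For vectorial minimizers, Esposito, Leonetti and Mingione \cite{ELM} obtained \eqref{HD} for $q/p<1+2/n$. Sch\"affner \cite{Sch} reached $q/p<1+2/(n-1)$ for $n\ge3$ and left optimality open. To our knowledge this is the best published condition, see \cite{BGS,Gm}; for $n=3$ and $p=2$ it reads $q<4$. De Filippis, Koch and Kristensen \cite{DKK} allow larger gaps under an additional quantified Legendre condition on $F$. For bounded minimizers, the dimension-free gap $2$ is due to Carozza, Kristensen and Passarelli di Napoli \cite{CKP1}, and Gmeineder \cite{Gm} has shown that its analogue at linear growth is sharp. Theorem~\ref{T1} shows that it is not sharp for any $p>2$.

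Our starting point is the work of Bul\'\i\v cek, Cupini, Stroffolini and Verde \cite{BCSV} on non-variational systems. They prove the analogues of Theorems~\ref{T1} and \ref{T2} for $q/p<1+2/n$, and for $q<p+2$, $p<n$ in the bounded case. They also admit $p<2$, and their condition on the skew-symmetric part is weaker than \eqref{skew}.

The usual route to \eqref{HD} is to show that $Du\in L^q_{\rm loc}$. We do not estimate this norm. Instead, fractional differentiability of $Du$ improves the integrability of the stress $A(Du)$, which in turn improves the differentiability. The use of the stress follows \cite{CKP2,DKK}, and working on spheres follows Bella and Sch\"affner \cite{BS}. In the examples we prescribe $Du$ and the stress first and construct $F$ afterwards, as \v Sver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MS} did for standard growth.

Section~\ref{S2} contains the algebraic inequalities. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{S3}, \ref{S4} and \ref{S5}, and Corollary~\ref{C} in Section~\ref{S6}.

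\section{Algebraic inequalities}\label{S2}

We write
\[
d=n-1,\qquad g=q-p,\qquad m=\tfrac12(p+q-2),
\]
so that $m+1-p=q-1-m=g/2$ and $q'<p'\le q/m\le2$. Let $b(\xi,\eta)=(A(\xi)-A(\eta))\cdot(\xi-\eta)$. By \eqref{pq},
\begin{equation}\label{mon}
b(\xi,\eta)\gtrsim(\jp\xi+\jp\eta)^{p-2}|\xi-\eta|^2\approx|V(\xi)-V(\eta)|^2\gtrsim|\xi-\eta|^p .
\end{equation}

\begin{lemma}\label{L1}
Assume \eqref{pq} and \eqref{skew}. For all $\xi,\eta$ and every probability measure $\mu$ with barycenter $\bar\eta$,
\begin{align}
|A(\xi)-A(\eta)|^2&\lesssim(\jp\xi+\jp\eta)^{q-2}\,b(\xi,\eta),\label{coco}\\
|A(\xi)|^{q'}&\lesssim\int b(\xi,\eta)\,d\mu(\eta)+\jp{\bar\eta}^q .\label{mean}
\end{align}
In particular $|A(\xi)|^{q'}\lesssim1+A(\xi)\cdot\xi$.
\end{lemma}

\begin{proof}
We first show that $A$ is angle-bounded in the sense of Brezis and Browder \cite{BB}:
\begin{equation}\label{three}
(A(\xi)-A(w))\cdot(w-\eta)\le Cb(\xi,\eta)\qquad\text{for all }\xi,\eta,w.
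\end{equation}
By mollification we may take $A$ smooth. The left side minus $b(\xi,\eta)$ equals
\[
A(\xi)\cdot(w-\xi)+A(w)\cdot(\eta-w)+A(\eta)\cdot(\xi-\eta).
\]
Put $l_1=|\xi-\eta|$ and $l_2=|w-\eta|$. By \eqref{mon}, this sum is at most the circulation of $A$ around the triangle $\xi w\eta$ minus $c(\jp\eta+l_2)^{p-2}l_2^2$. By Stokes' theorem and \eqref{skew}, the circulation is at most $C(\jp\eta+l_1+l_2)^{p-2}l_1l_2$. If $l_1\le\varepsilon l_2$ with $\varepsilon$ small, it is absorbed by the negative term. Otherwise it is at most $C_\varepsilon b(\xi,\eta)$. This proves \eqref{three}.

Let $\tau=A(\xi)-A(\eta)$, $Y=\jp\xi+\jp\eta$ and $w=\eta+\varepsilon Y^{2-q}\tau$. Then $|w|\lesssim Y$, and the left side of \eqref{three} is at least $\varepsilon(1-C\varepsilon)Y^{2-q}|\tau|^2$. This gives \eqref{coco}. Next let $\sigma=A(\xi)$ and $w=\varepsilon|\sigma|^{q'-2}\sigma$, and integrate \eqref{three} in $\eta$:
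\[
\varepsilon|\sigma|^{q'}\le C\int b(\xi,\eta)\,d\mu+|\sigma||\bar\eta|+C\big(\varepsilon^q|\sigma|^{q'}+\jp{\bar\eta}^q\big).
\]
For small $\varepsilon$, Young's inequality gives \eqref{mean}.
\end{proof}

\begin{lemma}\label{L2}
Let $p'\le\kappa\le q/m$ and $\theta=1-\frac{g}{2(m\kappa-p)}$. Given $\xi_1,\dots,\xi_5$, put $B=\sum_{i,j}b(\xi_i,\xi_j)$, $\tau=A(\xi_1)-2A(\xi_2)+A(\xi_3)$ and $v=\xi_4-\xi_5$. Then
\[
|\tau||v|\lesssim B^\theta|\tau|^{\kappa(1-\theta)} .
\]
\end{lemma}

\begin{proof}
Let $Y=\max_i\jp{\xi_i}$. By \eqref{coco}, $|\tau|^2\lesssim BY^{q-2}$. Comparing $\xi_4$ and $\xi_5$ with the largest $\xi_i$ in \eqref{mon}, we get $|v|^2\lesssim BY^{2-p}$. If $|\tau|\le Y^m$ use the second bound, and otherwise use the first together with $|v|\le2Y$. In both cases
\[
|\tau||v|\lesssim B^{1/2}|\tau|^{q/(2m)} .
\]
Also $|\tau||v|\lesssim B^{1/p}|\tau|$. Geometric means of these two inequalities give $|\tau||v|\lesssim B^\theta|\tau|^e$ whenever $\frac1p\le\theta\le\frac12$ and $p\theta+me=m+1$. The stated $\theta$ lies in this interval, and for it $e=\kappa(1-\theta)$.
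\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

Write $z=Du$, $\sigma=A(z)$ and $\Delta_hw=w(\cdot+h)-w$ for $h\in\R^n$, and set
\[
b_h=\Delta_h\sigma\cdot\Delta_hz\ge0,\qquad J_h=(\Delta_h\sigma)^T\Delta_hu,\qquad\beta_h=\dv J_h .
\]
We call $u\in W^{1,p}(B_1)\cap L^q(B_1)$ \emph{admissible} if $\sigma\in L^{q'}(B_1)$ and $\beta_h\ge b_h$ as distributions in $B_{1-|h|}$ for all $h$. Then $\beta_h$ is a nonnegative measure. Weak solutions in $W^{1,q}(B_1)$ are admissible, with $\beta_h=b_h$.

\begin{proposition}\label{P}
Let $u$ be admissible with $\|z\|_{L^p}+\|\sigma\|_{L^{q'}}\le\Lambda$. Assume {\rm i)} \eqref{gap}, or {\rm ii)} \eqref{gapb} and $\|u\|_{L^\infty}\le\Lambda$. Then $\|DV(z)\|_{L^2(B_{1/2})}\le C(n,N,p,q,\nu,L,\Lambda)$.
\end{proposition}

The proof takes up the next four subsections. All constants in it are uniform over the pairs $(A,u)$ satisfying these hypotheses.

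\subsection{The exponents}
For $0\le s\le2$ put
\begin{equation}\label{kappa}
\kappa(s)=\frac{q+s/a}{q-1},\qquad a=\frac{d-s}p\ \text{ in case i)},\qquad a=1\ \text{ in case ii)},
\end{equation}
with $\kappa(s)=\infty$ if $s\ge d$ in case i). This function is continuous and nondecreasing, and $\kappa(0)=q'$. For $q'\le\kappa\le q/m$ define the continuous function
\[
\Phi(s,\kappa)=\begin{cases}
1+\frac sp-d\big(\frac1p-\frac1{\kappa'}\big)&\text{if }\kappa\le p'\text{, in case i)},\\[2pt]
(p+s)/\kappa'&\text{if }\kappa\le p'\text{, in case ii)},\\[2pt]
1+s-\frac{sg}{2(m\kappa-p)}&\text{if }\kappa\ge p'.
\end{cases}
\]

\begin{lemma}\label{Lexp}
We have $\kappa(2)>q/m$, and $\Phi(s,\min\{\kappa(s),q/m\})>s$ for $0\le s<2$. In particular $d(\frac1p-\frac1q)<1$ in case {\rm i)}.
\end{lemma}

\begin{proof}
Note that $\Phi(s,q/m)=1+s/2$. If $\kappa=\kappa(s)$ is finite, then
\begin{equation}\label{E2}
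(q-1)(2m\kappa-2p-sg)=\frac{2ms}a-g\big((q-1)s-(q-2)\big).
\end{equation}
We claim that this is positive for $0\le s\le2$. This is clear at $s=0$. In case i) it follows from $g\Gamma<2mp$, because
\[
\Gamma=\max_{0<s\le2}\frac{((q-1)s-(q-2))(d-s)}s ;
\]
indeed this function of $s$ is concave, with critical point $\sqrt{d(q-2)/(q-1)}$. In case ii) the right side of \eqref{E2} is affine in $s$ and equals $4m-gq>0$ at $s=2$. The claim gives $\kappa(2)>q/m$ and settles the case $\kappa(s)\ge p'$.

Let $\kappa=\kappa(s)<p'$. In case i), $\Phi-s=1+(p-1)a-d/\kappa$ and
\begin{equation}\label{E1}
a(q-1)\big[\kappa(1+(p-1)a)-d\big]=d-ga\big(d-1-(p-1)a\big)\ge d-\frac{g(d-1)^2}{4(p-1)} .
\end{equation}
The last expression is positive exactly when the first inequality in \eqref{gap} holds. In case ii), $\Phi>s$ is equivalent to $s(g-1)<p$. This is clear if $g\le2$. If $g>2$, then $q>4$ and \eqref{gapb} gives $g<2+2(p-2)/q\le1+p/2$.
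\end{proof}

\subsection{A recursion for the differences}
For nonnegative functions $G_h(r)$ we write $G_h\prec|h|^s$ if for each $\varrho\in(\frac14,1)$ there are $\gamma,C,h_0>0$ such that
\[
\int_{1/4}^\varrho G_h(r)^\gamma\,dr\le C|h|^{\gamma s}\qquad\text{for }|h|\le h_0 .
\]
By H\"older's inequality such relations can be added, multiplied and raised to positive powers. We say that $P(s)$ holds if, for each $\varrho<1$, we have $\beta_h(B_\varrho)\le C|h|^s$ for small $h$.

For almost every $r$,
\begin{equation}\label{gauss}
\beta_h(B_r)=\int_{\partial B_r}J_h\cdot\frac xr\le\|\Delta_h\sigma\|_{L^{q'}(\partial B_r)}\|\Delta_hu\|_{L^q(\partial B_r)} .
\end{equation}
The right side is $\prec1$, by the embedding $W^{1,p}(\partial B_r)\subset L^q(\partial B_r)$ in case i) and by boundedness in case ii). Hence $P(0)$ holds. Put
\[
I_h(r)=\int_{\partial B_r}|\Delta_h^2\sigma||\Delta_h^2u| .
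\]

\begin{lemma}\label{Lrec}
If $I_h\prec|h|^{s'}$, then $P(s)$ holds for all $s\in[0,2]$ with $s<s'$.
\end{lemma}

\begin{proof}
The parallelogram identity gives $2J_h+2J_h(\cdot+h)=J_{2h}+(\Delta_h^2\sigma)^T\Delta_h^2u$. Taking the flux through $\partial B_r$ and using $\beta_h\ge0$, we find for almost every $r$
\[
4\beta_h(B_{r-|h|})\le\beta_{2h}(B_r)+I_h(r).
\]
Fix $\frac14<\varrho<\varrho'<1$. By Chebyshev's inequality, every subinterval of $[\varrho,\varrho']$ of length $|h|^\varepsilon$ contains such an $r$ with $I_h(r)\le C|h|^{s'-\varepsilon/\gamma}$. Choose $\varepsilon\in(0,1)$ with $\delta:=s'-s-\varepsilon/\gamma>0$. Since $2^s\le4$,
\[
|h|^{-s}\beta_h(B_\rho)\le|2h|^{-s}\beta_{2h}(B_{\rho+2|h|^\varepsilon})+C|h|^\delta\qquad\text{for }\varrho\le\rho\le\varrho'-2|h|^\varepsilon .
\]
Iterate until the shift has length in $(h_1/2,h_1]$, where $h_1$ is fixed so small that the radii stay below $\varrho'$. The errors form a geometric series, and the last term is bounded by $P(0)$.
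\end{proof}

\subsection{Integrability of the stress}

\begin{lemma}\label{Lstress}
Suppose that $\kappa=q'$, or that $P(s)$ holds and $q'<\kappa<\kappa(s)$. Then $\int_{\partial B_r+h}|\sigma|^\kappa\prec1$, where $h=0$ is allowed.
\end{lemma}

\begin{proof}
The case $\kappa=q'$ is Fubini's theorem. Otherwise choose $s'<s$ with $\kappa<\kappa(s')<\infty$, and let $a$ be the number associated with $s'$ in \eqref{kappa}. For dyadic $R\le R_0$, with $R_0$ small, let $z_R(x)$ be the mean of $z$ on $B_R(x)$, and let $\bar b_R(x)$ be the mean of $b_y(x)$ over $|y|<R$. By $P(s)$, the integral of $\bar b_R$ over a fixed interior ball is $\lesssim R^s$. Write $\Sigma=\partial B_r+h$ and
\[
M(r)=1+\sum_RR^{-s'}\Big(\int_\Sigma\bar b_R+\frac1R\int_{\{\operatorname{dist}(\cdot,\Sigma)<R\}}\bar b_{4R}\Big).
\]
Then $\int_{1/4}^\varrho M\,dr\lesssim1$. In case i), \eqref{mon} gives for $x\in\Sigma$
\[
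|z_R(x)-z_{2R}(x)|^p\lesssim R^{-n}\int_{B_R(x)}\bar b_{4R}\lesssim MR^{s'-d}=MR^{-ap}.
\]
Summing over the scales, we get $\jp{z_R}\lesssim MR^{-a}$ on $\Sigma$. In case ii) the same bound follows from the divergence theorem. By \eqref{mean},
\[
|\sigma|^{q'}\le C\bar b_R+CM^qR^{-aq}\qquad\text{on }\Sigma .
\]
Thus the integral of $|\sigma|^{q'}$ over $\Sigma\cap\{|\sigma|^{q'}>2CM^qR^{-aq}\}$ is $\lesssim MR^{s'}$. Decomposing $\Sigma$ according to these levels,
\[
\int_\Sigma|\sigma|^\kappa\lesssim M^{C}\Big(1+\sum_RR^{s'-a(\kappa(q-1)-q)}\Big).
\]
The series converges because $\kappa<\kappa(s')$.
\end{proof}

\subsection{The iteration}
Assume $P(s)$, and let $\kappa\le q/m$ be as in Lemma~\ref{Lstress}. We claim that
\begin{equation}\label{flux}
I_h\prec|h|^{\Phi(s,\kappa)} .
\end{equation}
Since $\Delta_h^2u(x)=\int_0^1\Delta_hz(x+th)h\,dt$, \eqref{mon} gives
\[
\|\Delta_h^2u\|_{L^p(\partial B_r)}\prec|h|^{1+s/p},\qquad\|\Delta_h^2u\|_{W^{1,p}(\partial B_r)}\prec|h|^{s/p}.
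\]
Suppose that $\kappa\le p'$, so that $p\le\kappa'\le q$. Then $\|\Delta_h^2u\|_{L^{\kappa'}(\partial B_r)}\prec|h|^{\Phi(s,\kappa)}$. In case i) this is the Gagliardo--Nirenberg inequality on the sphere, with interpolation parameter $d(\frac1p-\frac1{\kappa'})<1$. In case ii) it is interpolation with $L^\infty$. H\"older's inequality gives \eqref{flux}.

If $\kappa\ge p'$, apply Lemma~\ref{L2} to the values of $z$ at $x+kh$, $k=0,1,2,1+t,t$. By $P(s)$ we have $\int_0^1\int_{\partial B_r}B\,dt\prec|h|^s$, and
\begin{equation}\label{flux2}
I_h(r)\lesssim|h|\Big(\int_0^1\!\int_{\partial B_r}B\,dt\Big)^\theta\Big(\int_{\partial B_r}|\Delta_h^2\sigma|^\kappa\Big)^{1-\theta}.
\end{equation}
This proves \eqref{flux}, as $\Phi=1+s\theta$.

Let $s_*$ be the supremum of the $s\in[0,2)$ for which $P(s)$ holds, and suppose $s_*<2$. By Lemma~\ref{Lexp} and continuity we can choose $s,\kappa$ as above with $\Phi(s,\kappa)>s_*$; if $s_*=0$, take $s=0$ and $\kappa=q'$. Then \eqref{flux} and Lemma~\ref{Lrec} give a contradiction. Hence $P(s)$ holds for all $s<2$.

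As $\kappa(2)>q/m$, Lemma~\ref{Lstress} now applies with some $\kappa>q/m$. Moreover, by \eqref{coco}, H\"older's inequality and $P(1)$,
\[
\|\Delta_h\sigma\|_{L^{p/m}(\partial B_r+y)}\lesssim\|b_h\|_{L^1(\partial B_r+y)}^{1/2}\,\|\jp z+\jp{z(\cdot+h)}\|_{L^p(\partial B_r+y)}^{(q-2)/2}\prec|h|^{1/2}
\]
for $y\in\{0,h\}$. Interpolating, $\int_{\partial B_r}|\Delta_h^2\sigma|^{q/m}\prec|h|^\varepsilon$ for some $\varepsilon>0$. Now use \eqref{flux2} with exponent $q/m$, so that $\theta=\frac12$. We obtain $I_h\prec|h|^{1+(s+\varepsilon)/2}$ for every $s<2$. Lemma~\ref{Lrec} gives $P(2)$, and by \eqref{mon}, $\int_{B_{1/2}}|\Delta_hV(z)|^2\le C|h|^2$. Proposition~\ref{P} is proved.

\subsection{Solutions and minimizers}
By scaling and covering, it remains to check the hypotheses of Proposition~\ref{P} on small balls. We suppose $B_2\Subset\Omega$.

\emph{Solutions.} In case ii), test \eqref{sys} with $\zeta^qu$, where $\zeta$ is a cut-off function. Since $|z|^p+|\sigma|^{q'}\lesssim1+\sigma\cdot z$, Young's inequality bounds $z$ in $L^p$ and $\sigma$ in $L^{q'}$ locally. In case i), the Sobolev--Poincar\'e inequality on spheres gives, for almost every $r\in(\frac12,1)$,
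\[
\int_{B_r}|\sigma|^{q'}\lesssim1+\int_{B_r}\sigma\cdot z\lesssim1+\|\sigma\|_{L^{q'}(\partial B_r)}\|z\|_{L^p(\partial B_r)} .
\]
Choosing a good $r\in(\rho,\rho')$, we get $\int_{B_\rho}|\sigma|^{q'}\le\frac12\int_{B_{\rho'}}|\sigma|^{q'}+C(\rho'-\rho)^{-c}$, with $C$ depending on $\|z\|_{L^p(B_1)}$ and $c=c(p,q)$. The standard iteration \cite[Lemma~6.1]{Giu} bounds $\int_{B_{1/2}}|\sigma|^{q'}$.

\emph{Minimizers in case {\rm i)}.} We approximate as in \cite{ELM}. Let $u_\varepsilon$ be the mollification of $u$, and choose $\delta_\varepsilon\in(0,1)$ with $\delta_\varepsilon\int_{B_1}\jp{Du_\varepsilon}^q\to0$. Let $v_\varepsilon$ minimize $\int_{B_1}F(Dv)+\delta_\varepsilon\jp{Dv}^q$ in $u_\varepsilon+W_0^{1,q}(B_1)$. Jensen's inequality gives $\limsup\int_{B_1}F(Dv_\varepsilon)\le\int_{B_1}F(Du)$. By minimality and strict convexity, $v_\varepsilon\rightharpoonup u$ in $W^{1,p}$. The estimate for solutions applies uniformly to $v_\varepsilon$. It makes $Dv_\varepsilon$ locally compact in $L^2$, and so it passes to the limit.

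\emph{Minimizers in case {\rm ii)}.} We show that $u$ itself is admissible. Let $\eta=\zeta^q$ with $\zeta\in C_c^\infty(B_2)$, $0\le\zeta\le1$, and let $w=\eta(\varphi-u)$ with $\varphi$ smooth. Then
\[
z+Dw=(1-\eta)z+\eta\big(D\varphi+(\varphi-u)\otimes D\eta/\eta\big),
\]
so $F(z+Dw)\le F(z)+C$ by convexity. Minimality and monotone convergence of the difference quotients show that $\sigma\cdot Dw$ is integrable and $\int\sigma\cdot Dw\ge0$. For $\varphi=0$ we have $\sigma\cdot Dw\le-\frac12\eta\,\sigma\cdot z+C$, which gives the local bounds for $z$ and $\sigma$. Varying $\varphi$ and $\zeta$, we then obtain
\[
\dv\sigma=0,\qquad\dv(\sigma^Tu)\ge\sigma\cdot z .
\]
Let $\tilde\sigma$ be a translate of $\sigma$. Then $\dv(\tilde\sigma^Tu_\varepsilon)=\tilde\sigma\cdot z_\varepsilon\le F^*(\tilde\sigma)+(F(z))_\varepsilon$, where $F^*$ is the convex conjugate. The right side converges in $L^1_{\rm loc}$, since $0\le F^*(\sigma)\le\sigma\cdot z$. By Fatou's lemma, $\tilde\sigma\cdot z\in L^1_{\rm loc}$ and $\dv(\tilde\sigma^Tu)\le\tilde\sigma\cdot z$. Expanding $J_h$ into its four terms gives $\beta_h\ge b_h$. This completes the proof of Theorem~\ref{T1}. \qed

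\section{Proof of Theorem~\ref{T2}}\label{S4}

We use the approximation of \cite{BCSV}. For $0<\varepsilon<1$ the maps $A_\varepsilon(\xi)=A(\xi)+\varepsilon\jp\xi^{q-2}\xi$ satisfy \eqref{pq} and \eqref{skew} uniformly. Monotone operator theory gives $u_\varepsilon\in u_0+W_0^{1,q}$ such that $\sigma_\varepsilon=A_\varepsilon(Du_\varepsilon)$ is divergence free. By Lemma~\ref{L1},
\[
\int_\Omega|Du_\varepsilon|^p+|\sigma_\varepsilon|^{q'}\lesssim1+\int_\Omega\sigma_\varepsilon\cdot Du_\varepsilon=1+\int_\Omega\sigma_\varepsilon\cdot Du_0 ,
\]
so the left side is bounded. Under the sign condition, testing the $\alpha$-th equation with $(\pm u_\varepsilon^\alpha-\|u_0\|_\infty)_+$ gives $|u_\varepsilon^\alpha|\le\|u_0\|_\infty$. Theorem~\ref{T1} therefore bounds $V(Du_\varepsilon)$ in $W^{1,2}_{\rm loc}$. Along a subsequence, $u_\varepsilon\rightharpoonup u$ in $W^{1,p}$ and $Du_\varepsilon\to Du$ almost everywhere. Hence $\sigma_\varepsilon\rightharpoonup A(Du)$ in $L^{q'}$, and $u$ has the required properties. \qed

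\section{Proof of Theorem~\ref{T3}}\label{S5}

\subsection{An extension lemma}
Put
\[
\Psi(S,Y)=\min\{S^2Y^{2-q},S^{q'}\}.
\]
This function is increasing and doubling in $S$, and nonincreasing in $Y$. Young's inequality gives
\begin{equation}\label{young}
Sv\le\varepsilon\Psi(S,Y)+C_\varepsilon(Y^{q-2}v^2+v^q)\qquad(S,v\ge0).
\end{equation}
The following is a weighted form of the convex envelope construction of \cite{ALM}.

\begin{lemma}\label{Lext}
Let $(z_i,\sigma_i,f_i)\in\R^{N\times n}\times\R^{N\times n}\times\R$ be any family such that
\[
f_j-f_i-\sigma_i\cdot(z_j-z_i)\gtrsim|V(z_i)-V(z_j)|^2+\Psi(|\sigma_i-\sigma_j|,\jp{z_j})\qquad\text{for all }i,j,
\]
and $\jp{z_i}\le\lambda(z_i)$ for some linear functional $\lambda$. Then there is a $(p,q)$-integrand with $F(z_i)=f_i$ and $DF(z_i)=\sigma_i$.
\end{lemma}

\begin{proof}
Let $G_k(w)=\jp w^k$ and
\[
D_k(w,z)=G_k(w)-G_k(z)-DG_k(z)\cdot(w-z)\approx\jp z^{k-2}|w-z|^2+|w-z|^k .
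\]
Distinguishing whether $|w-z|\le\jp z$, we see that $\Psi(|DG_p(w)-DG_p(z)|,\jp z)\lesssim D_p(w,z)$. So we may subtract the values and gradients of $\varepsilon G_p$ from the data, with $\varepsilon$ small, and keep the lower bound by $\Psi$. It suffices to extend the new data by a convex $F_0$ with $D^2F_0(w)\lesssim\jp w^{q-2}$.

Let $l_i(w)=f_i+\sigma_i\cdot(w-z_i)$. By \eqref{young} there is $K$ with $l_i\le l_j+KD_q(\cdot,z_j)$ for all $i,j$. Put $Q_j=l_j+2KD_q(\cdot,z_j)$ and let $F_0$ be the convex envelope of $\inf_jQ_j$. Since $l_i\le F_0\le Q_i$, it has the prescribed values and gradients.

Fix $w$, an index $i_0$, and $\delta\in(0,1)$. Take a convex combination $w=\sum\theta_kw_k$ with $\sum\theta_kQ_{j_k}(w_k)\le F_0(w)+\delta$. Then
\[
K\sum\theta_kD_q(w_k,z_{j_k})\le F_0(w)+1-l_{i_0}(w)\lesssim\jp w^q ,
\]
so $\sum\theta_k|w_k-z_{j_k}|\lesssim\jp w$. Hence $\sum\theta_k\jp{z_{j_k}}\le\lambda(\sum\theta_kz_{j_k})\lesssim\jp w$, and so $\sum\theta_k|w_k|\lesssim\jp w$. The points with $|w_k|\le C\jp w$ thus carry total weight $\theta\ge\frac12$. Moving only these points by $\pm v/\theta$ and letting $\delta\to0$, we get
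\[
F_0(w+v)+F_0(w-v)-2F_0(w)\lesssim\jp w^{q-2}|v|^2\qquad\text{for }|v|\le1.\qedhere
\]
\end{proof}

\subsection{Choice of the profiles}
We say that a positive function $W$ on $(0,\infty)$ has \emph{slope at most $a$} if $W$ is nonincreasing and $r^aW$ is nondecreasing. We shall choose numbers
\[
1<s<d,\qquad\alpha=d-s,\qquad\frac2g\le a_0\le a\le\frac\alpha p,\qquad\ell<d,\qquad\delta>0,
\]
and functions $Z$ and $S$ of slopes at most $a$ and $\ell$ such that, for $0<r\le R\le1$,
\begin{gather}
r^{-a_0}\lesssim Z(r)\lesssim r^{-a},\qquad S\lesssim Z^m,\qquad rSZ\lesssim r^{-\alpha},\label{W1}\\
r^d\,\Psi(S(r),Z(R))\lesssim r^\delta R^s .\label{W2}
\end{gather}
Here $Z(r)$ will be the size of $Du$ at distance $r$ from an axis, and $S(r)$ a bound for the stress. With $\kappa=(q+s/a)/(q-1)$, a geometric mean of the two terms in $\Psi$ gives
\begin{equation}\label{psik}
\Psi(S,Y)\le S^\kappa Y^{-s/a}\qquad\text{if }s/a\le q-2 .
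\end{equation}

\emph{Case A: the first inequality in \eqref{bad} holds and the second does not.}
Let $a_1=\frac{n-2}{2(p-1)}$ and $s_1=d-pa_1\ge1$. We claim that $s_1\le2$. Otherwise $(n-2)(p-2)>2(p-1)$, or equivalently $(n-4)(p-2)>2$, and so
\[
q_1<(p-2)\Big(\frac{n-4}2+\frac{n^2}{2(n-2)}\Big)\le2(n-1)(p-2).
\]
At $q=q_1$ we have $(n-3)qg-2p(q+p-2)=g\big(2(p-2)-\frac{q}{n-1}\big)$, which is then positive. Thus $q_2<q_1$, contrary to our assumption.

Equality holds in \eqref{E1} at $a=a_1$, the expression there is negative, and $a_1g>2$. So we can take $a$ near $a_1$ such that $s:=d-pa\in(1,2)$, $ag>2$ and $\delta:=d-\kappa\ell>0$, where $\ell=1+(p-1)a$. Put
\[
a_0=a,\qquad Z=r^{-a},\qquad S=r^{-\ell}.
\]
Then \eqref{W1} is immediate, and \eqref{W2} follows from \eqref{psik}, as $s/a<g\le q-2$.

\emph{Case B: there is $a$ with $d/q<a<(d-2)/p$ and $aqg>4m$.}
The second inequality in \eqref{bad} implies $(d-2)g>2p$, that is, $d/q<(d-2)/p$. It therefore puts us in this case, with $a$ close to $(d-2)/p$. The hypotheses for the bounded example put us in this case with $a<1$ close to $1$.

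Since $dg>2q$, we can fix $s>2$ so close to $2$ that
\[
ap<\alpha,\qquad aqg>2sm,\qquad dg>2(s-1)q .
\]
The second inequality says that $m\kappa<q$; hence $\kappa<2$ and $s/a<q-2$. Let $a_0=d/q$, $\ell=\max\{d/q',\alpha+1\}$, $r_0=\frac12$, $r_j=r_{j-1}^J$ with $J$ large, and $Z_j=r_j^{-a_0}$. Define
\[
Z=\max\Big\{r^{-a_0},\ \sup_{j\ge1}\min\{(r_{j-1}/r)^a,Z_j\}\Big\},\qquad S=\max\Big\{1,\ \sup_{j\ge1}S_j\Big\},
\]
where $S_j=Z_j^m\min\{1,(r_j/r)^\ell\}$. Since $a_0m\le\ell$, we have $S\le r^{-a_0m}\le Z^m$ on $(0,1]$. Also $Z(r_j)=Z_j$ and $S(r_j)=Z_j^m$. The function $r^{1+\alpha}S_jZ$ is largest at $r_j$, where it equals $r_j^{1-s+dg/(2q)}\le1$. This proves \eqref{W1}.

It suffices to check \eqref{W2} for each $S_j$, the constant $1$ being harmless. First let $r=r_j$. If $Z(R)\ge Z_j$, the left side is at most $r_j^dZ_j^p=r_j^{dg/q}$, and $dg/q>s$. Otherwise $Z(R)\ge(r_{j-1}/R)^a$, and by \eqref{psik} the left side is at most $Z_j^{m\kappa-q}r_{j-1}^{-s}R^s$. For large $J$ and small $\delta\le\alpha$, both bounds are at most $r_j^\delta R^s$. For $r\ge r_j$ the left side is nonincreasing in $r$, because $\ell q'\ge d$. For $r<r_j$ it is at most $(r/r_j)^dr_j^\delta\max\{R,r_j\}^s\le r^\delta R^s$.

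Finally, we convolve $Z$ and $S$ in the variable $\log r$. This keeps the slopes and changes the values by bounded factors. So in both cases we may assume $|Z^{(k)}|\lesssim_kr^{-k}Z$ and $|S^{(k)}|\lesssim_kr^{-k}S$.

\subsection{Blocks}
Let $\Omega=\{X=(x,t)\in\R^d\times\R:|x|<1,\ |t|<1\}$, and let $\Omega_0$ be $\Omega$ without its axis. Write $r=|x|$, $\theta=x/r$ and $Z(x)=Z(r)$, and likewise for other radial functions. Split matrices as $\sigma=(\sigma',\sigma_n)$. A complex component counts as two real ones.

A \emph{block} is a smooth triple $(u,\sigma,f)$ on $\Omega_0$ with $\dv\sigma=0$ and $df=\sigma\cdot dz$, where $z=Du$. For $X=(x,t)$ and $Y=(y,\tau)$, its \emph{kernel} and its \emph{cost} are
\begin{align*}
\cB(X,Y)&=f(Y)-f(X)-\sigma(X)\cdot(z(Y)-z(X)),\\
\cD(X,Y)&=(Z(x)+Z(y))^{p-2}|z(X)-z(Y)|^2+\Psi(|\sigma(X)-\sigma(Y)|,Z(y)).
\end{align*}
If several blocks are placed in different components, their kernels add, and the total cost is bounded by a multiple of the sum of the costs. Multiplying $\sigma$ and $f$ by a constant multiplies the kernel by it. Our aim is a block with $\cB\gtrsim\cD$.

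Let $\rho=\min\{|x|,|y|\}$. Call $(X,Y)$ \emph{near} if $|x-y|\le\rho/2$, and \emph{far} otherwise. Put $\Theta=S^2Z^{2-q}$, so that $\Theta\lesssim Z^p\lesssim r^{-\alpha}$, and
\[
E=\rho^{-\alpha}\min\Big\{1,\frac{|x-y|^2}{\rho^2}\Big\},\qquad
H=\begin{cases}\Theta(x)|t-\tau|^2&\text{for near pairs},\\ \Psi(S(x),Z(y))&\text{for far pairs}.\end{cases}
\]
A block has $\cD\lesssim E+H$ as soon as
\begin{equation}\label{std}
|z|+r|D_xz|\lesssim Z,\qquad|\partial_tz|^2\lesssim\Theta Z^{2-p},\qquad|\sigma|+|\partial_t\sigma|+r|D_x\sigma|\lesssim S .
\end{equation}
To see this, use the derivative bounds for near pairs and the size bounds for far pairs.

\medskip\noindent\textbf{Block 1:} $\cB_1\gtrsim E$ and $\cD_1\lesssim E+H$.

Let $b_0=\alpha-a_0$, $R=|y|$, $\omega=y/R$ and $c=\theta\cdot\omega$. We arrange that
\begin{equation}\label{hom}
\sigma(X)\cdot z(Y)=r^{-b_0}R^{-a_0}k(c),\qquad k(1)>0,\qquad k(1)-k(c)\gtrsim1-c .
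\end{equation}
Then $f=\frac{a_0}\alpha k(1)r^{-\alpha}$ satisfies $df=\sigma\cdot dz$, and
\[
\cB_1=k(1)\Big[\frac{a_0}\alpha R^{-\alpha}+\frac{b_0}\alpha r^{-\alpha}-r^{-b_0}R^{-a_0}\Big]+r^{-b_0}R^{-a_0}(k(1)-k(c))\gtrsim E,
\]
because the bracket is comparable to $\rho^{-\alpha}\min\{1,(r-R)^2/\rho^2\}$.

In Case A take a scalar radial $u$ with $z=(r^{-a_0}\theta,0)$, and put $\sigma'=r^{-b_0}\theta$, $\sigma_n=-t\dv_x\sigma'$. Then $k(c)=c$ and \eqref{std} holds.

In Case B let $\beta(c)=1-K_0(1-c)$, $D=d-1-b_0>0$, $\gamma=(b_0c\beta-(1-c^2)\beta')/D$, and
\[
v(x,y)=r^{-b_0}R^{1-a_0}\big(\gamma(c)\theta+\beta(c)\omega\big).
\]
The choice of $\gamma$ makes $\dv_xv=0$. As $\beta$ and $\gamma$ are polynomials, $v$ is a finite sum $\sum_i(\sigma')^i(x)u^i(y)$ with linearly independent $u^i$, where $u^i$ and $(\sigma')^i$ are homogeneous of degrees $1-a_0$ and $-b_0$. Hence each $(\sigma')^i$ is divergence free, and we put $\sigma_n=0$. Now $\sigma(X)\cdot z(Y)=\dv_yv$ has the form \eqref{hom} with $k=(1-a_0)c\gamma+(1-c^2)\gamma'+(d-a_0)\beta$. Substituting,
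\[
Dk=Q-K_0(1-c)\big[Q-(\alpha+1)c(1+c)\big],\qquad Q=(d-1)s+a_0b_0(1-c^2).
\]
The bracket is at least $(d+1)(s-2)>0$, so \eqref{hom} holds for large $K_0$. The map $z$ satisfies \eqref{std}. Since $\alpha\le a_0q$, we have $r^{-2b_0}Z^{2-q}+r^{-b_0q'}\lesssim r^{-\alpha}$, and therefore $\cD_1\lesssim E$.

\medskip\noindent\textbf{Block 2:} $u=Z(r)x$, $\sigma=0$, $f=0$.

This block satisfies \eqref{std}, has $\cB_2=0$, and $\operatorname{tr}z'\ge(d-a)Z$. It provides the functional $\lambda$ in Lemma~\ref{Lext}.

\medskip\noindent\textbf{Block 3:} \eqref{std} holds, $\cB_3\ge cH-CE$ for near pairs, and $|\cB_3|\lesssim E+H$ for far pairs.

Let $U=SZ^{2-q}$ and $\mu=\dv_x(Sx)\approx S$. By \eqref{W1} and $a_0g\ge2$,
\begin{equation}\label{U}
SU=\Theta,\qquad U^2/r^2\lesssim\Theta Z^{2-p}\lesssim Z^2 .
\end{equation}
The first component is $u=t^2U/2$, with $\sigma=(-Sx,t\mu)$. Put $f=t^2(\mu U-rSU')/2$. Then
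\[
df-\sigma\cdot dz=t^2\psi(r)\,dr,\qquad\psi=\tfrac12(\mu U-rSU')'+\tfrac12rSU''-\mu U',
\]
and $|\psi^{(k)}|\lesssim\Theta r^{-1-k}$. A second, complex component removes this defect. It is radial, with gradient $(\zeta\theta,0)$ where $\zeta=Z(r)e^{i\log r}$, so that $|\zeta'|\ge Z/r$. Its stress is
\[
\big(t^2P\theta,\,-\tfrac13t^3\dv_x(P\theta)\big),\qquad P=\psi\zeta'/|\zeta'|^2 .
\]
Here $|P|\lesssim\Theta/Z\lesssim rS$ by \eqref{U}. The two components together form a block satisfying \eqref{std}, with $|\sigma'|\lesssim rS$ and $|z_n|\lesssim U$.

For a near pair let $X'=(x,\tau)$. Then
\[
\cB_3(X,Y)=\cB_3(X,X')+\cB_3(X',Y)+(\sigma(X')-\sigma(X))\cdot(z(Y)-z(X')).
\]
The first term equals $\mu U(t-\tau)^2/2\gtrsim H$. For each matrix entry, the product of the sizes of $\sigma$ and $z$ is $\lesssim\Theta$. So the other two terms are $O(\Theta|x-y|^2/r^2+\Theta|t-\tau||x-y|/r)$, which gives the bound for near pairs.

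For a far pair, $|f|+|\sigma\cdot z|\lesssim\Theta\lesssim E$ at both points. By \eqref{W1} and the slope of $Z$, we have $|\sigma'(X)||z'(Y)|\lesssim|x|^{-\alpha}Z(y)/Z(x)\lesssim E$. Finally, by \eqref{young} and $U\lesssim Z$, we have $|\sigma_n(X)||z_n(Y)|\lesssim S(x)U(y)\lesssim H+\Theta(y)$.

\medskip\noindent\textbf{Block 4} (Case B only): $\cB_4\ge0$ and $\cD_4\lesssim\cB_4+E+H$ for near pairs; $|\cB_4|\lesssim E$ and $\cD_4\lesssim E+H$ for far pairs.

Let $h_j=Z_j^{-g/2}$, so that $h_j\le r_j$ and $h_j/r_j\to0$. Fix a nonzero $\chi_0\in C_c^\infty(\{1<|x|<2\})$ and put $\varphi_j=Z_jh_j\chi_0(x/r_j)e^{ix_1/h_j}$. The block is
\[
u=\sum_j\varphi_j,\qquad\sigma=\sum_jZ_j^{p-2}(D_x\varphi_j,-t\Delta\varphi_j),\qquad f=\tfrac12\sum_jZ_j^{p-2}|D\varphi_j|^2 .
\]
We have $|z|\lesssim Z$, $|\sigma'|\lesssim Z^{p-1}$ and $|\sigma|\lesssim S$, which settles far pairs. A near pair meets at most one support, say the $j$-th, and then $\cB_4=\frac12Z_j^{p-2}|D\varphi_j(x)-D\varphi_j(y)|^2$. The function $h_j\Delta\varphi_j-i\partial_1\varphi_j$ has Lipschitz constant $\lesssim Z_j/r_j$. Since $h_j^{-2}=Z_j^g$ and $\Theta(r_j)\approx Z_j^p$,
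\[
Z_j^{2-q}|\sigma_n(X)-\sigma_n(Y)|^2\lesssim\cB_4+Z_j^p\big(|x-y|^2/r_j^2+|t-\tau|^2\big)\lesssim\cB_4+E+H .
\]
The contributions of $z$ and $\sigma'$ to the cost are $\lesssim\cB_4$.

\subsection{The block for far pairs}
It remains to pay for $H$ on far pairs. We do this with stresses that concentrate near the axis, paired with gradients that oscillate on a much larger scale.

Call $w:\mathbb Z^d\to[0,\infty)$ a \emph{gauge} if it is even and $w(\xi+\xi')\le2w(\xi)+2w(\xi')$. Let $|w|$ be the sum of its values on the standard basis. Then $w(\xi)\le C_\xi|w|$, and the sum of the values on any fixed basis of $\mathbb Z^d$ is comparable to $|w|$. An example is $w(\xi)=1-\chi\cos(\xi\cdot v)$ with $0\le\chi\le1$ and $v\in\R^d$.

\begin{lemma}\label{Lconc}
Let $d\ge2$ and $0<\ell<d$. There are a finite set $\Xi\subset\mathbb Z^d\setminus\{0\}$ and a constant $C_0$ with the following property. If $e$ has slope at most $\ell$ and $0<r_-<r_+$, there are functions $k_\xi=\sum_\zeta\partial_\zeta\phi_{\xi\zeta}$, $\xi\in\Xi$, with $\zeta$ running through a fixed basis of $\xi^\perp$, such that
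\begin{equation}\label{conc}
\sum_{\xi\in\Xi}k_\xi(x)w(\xi)\ge e(r)|w|\qquad\text{for }C_0r_-\le r\le r_+/C_0\text{ and every gauge }w.
\end{equation}
The $\phi_{\xi\zeta}$ are real, smooth, supported in $\{r_-\le r\le r_+\}$, and $|D^i\phi_{\xi\zeta}|\le C_0e(r)r^{1-i}$ for $i\le2$.
\end{lemma}

\begin{proof}
Let $\mathcal K_\xi$ be the space of sums $\sum_\zeta\partial_\zeta\phi_\zeta$ with $\zeta\perp\xi$ and $\phi_\zeta\in C_c^\infty(\R^d\setminus\{0\})$. It contains every function in $C_c^\infty(\{\xi\cdot x>0\})$ with zero integral on each hyperplane orthogonal to $\xi$. We first find, for large $T$, functions $k^0_\xi\in\mathcal K_\xi$ with
\begin{equation}\label{step}
\sum_\xi k_\xi^0w(\xi)\ge\big(cT^d\mathbf 1_{\{1\le Tr\le2\}}-C\mathbf 1_{\{1/C\le r\le C\}}\big)|w|,
\end{equation}
where $\Xi$, $c$ and $C$ do not depend on $T$.

Take a finite nonnegative partition of unity on $\{1\le r\le2\}$, so fine that for each member $\omega$ there is a basis $\xi_1,\dots,\xi_d$ of $\mathbb Z^d$ with $\xi_i\cdot x>0$ on the support of $\omega$. Use the coordinates $x_i=\xi_i\cdot x$. Fix $\psi\in C_c^\infty((1,2))$ with $\psi\ge0$ and $\int\psi=1$. Put $\omega_T=T^d\omega(T\,\cdot)$ and
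\[
\pi=\Big(\int\omega_T\,dx_2\cdots dx_d\Big)\psi(x_2)\cdots\psi(x_d).
\]
Then $\omega_T-\pi\in\mathcal K_{\xi_1}$. For $\eta\in\{\xi_2,\xi_1+\xi_2\}$, apply the same operation to $\pi$ in the coordinates $(\eta\cdot x,x_1,x_3,\dots,x_d)$. This gives $\pi_\eta$ with $\pi-\pi_\eta\in\mathcal K_\eta$. The marginal of $\pi$ in $\eta\cdot x$ is the convolution of $\psi$ with a measure of bounded mass supported in $[0,1]$. So $\pi_\eta$ is bounded and supported in an annulus, both independently of $T$. As $w(\xi_1)\le2\sum_\eta w(\eta)$ and $\pi\ge0$,
\[
(\omega_T-\pi)w(\xi_1)+2\sum_\eta(\pi-\pi_\eta)w(\eta)\ge\omega_Tw(\xi_1)-2\sum_\eta\pi_\eta w(\eta).
\]
Summing over the cyclic permutations of the basis and over $\omega$ gives \eqref{step}.

Now put $k_\xi(x)=\sum_\lambda e(\lambda)k_\xi^0(x/\lambda)$, the sum being over those dyadic $\lambda$ for which all the rescaled potentials are supported in $\{r_-\le r\le r_+\}$. If $C_0$ is large depending on $T$, then in the range of \eqref{conc} the positive terms from \eqref{step} contribute at least $cT^de(Tr)\ge cT^{d-\ell}e(r)$. The negative terms contribute at most $C'e(r)$, with $C'$ independent of $T$. Fix $T$ large.
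\end{proof}

\noindent\textbf{Block 5:} \eqref{std} holds, $\cB_5\ge-CE$ for near pairs, and $\cB_5\ge cH-CE$ for far pairs.

This block does not depend on $t$, and it has $f=0$ and $\sigma_n=0$. Increase $\ell<d$ so that $d-\ell\le\delta/2$. Let $K$ be a large integer, let $\rho_1$ be small depending on $K$, and put
\[
\rho_{j+1}=\rho_j^{1+\delta/(2s)},\qquad\eta_j=\rho_j^{q/p},\qquad W_j=Z(\rho_j),\qquad\mathcal A_j=\{\eta_j\le r\le\rho_j\},
\]
\[
e_j(r)=\min\big\{\rho_j^{-\alpha}(\rho_j/r)^\ell,\ W_jS(r),\ \eta_j^{-\alpha}\big\}.
\]
The annuli $\mathcal A_j$ have bounded overlap.

\emph{Step 1: one scale.} Apply Lemma~\ref{Lconc} to $e_j$ with $r_-=4\eta_j$ and $r_+=\rho_j/K$. Let $\chi$ be a cut-off function equal to $1$ on $B_1$ and supported in $B_2$. For each $\xi\in\Xi$ and $k\in\{K,K+1\}$, write $\hat\xi=\xi/|\xi|$ and $\varpi=k\xi/\rho_j$, and define one complex component by
\[
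u(x)=W_j\,\chi(x/\rho_j)\frac{e^{i\varpi\cdot x}}{i|\varpi|},\qquad
\sigma'=\frac1{W_j}\sum_\zeta\Big[\partial_\zeta(\phi_{\xi\zeta}e^{i\varpi\cdot x})\,\hat\xi-\partial_{\hat\xi}(\phi_{\xi\zeta}e^{i\varpi\cdot x})\,\zeta\Big].
\]
Then replace $u$ by $u-\chi(x/\eta_j)(u-u(0))$. Denote the collection of these components by $(u^j,\sigma^j)$.

The gradient $z^j$ is supported in $\{\eta_j\le r\le2\rho_j\}$. The stress is divergence free, and $|\sigma^j|+r|D\sigma^j|\lesssim e_j/W_j\le S$ with a constant independent of $K$, because $r|\varpi|\lesssim1$ on its support. So \eqref{std} holds. In each component $\hat\xi\cdot\sigma'=W_j^{-1}k_\xi e^{i\varpi\cdot x}$, and $z'=W_j\hat\xi e^{i\varpi\cdot x}$ for $2\eta_j\le r\le\rho_j$. Hence $\sigma^j\cdot dz^j=0$, and we have a block. For $|y|\ge2\eta_j$ its kernel is
\[
\cB^j=\sum_{k=K}^{K+1}\sum_\xi k_\xi(x)\big(1-\chi(y/\rho_j)\cos(k\xi\cdot v)\big)+O\Big(\frac{e_j(x)}K\Big)\mathbf 1_{\{\rho_j<|y|<2\rho_j\}},
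\]
where $v=(y-x)/\rho_j$. We claim that, for $K$ large,
\begin{equation}\label{one}
\cB^j\ge\mathbf 1_{\mathcal A_j}(x)\big(c\,e_j(x)\mathbf 1_{\{\text{far},\ |y|\ge\rho_j\}}-CE\big).
\end{equation}

First let $x$ be in the range of \eqref{conc}. If $2\eta_j\le|y|\le\rho_j$, then $\cB^j\ge0$. If $|y|\ge2\rho_j$, then $\cB^j\ge e_j(x)$. If $\rho_j\le|y|\le2\rho_j$, then $\frac12\le|v|\le3$ and
\[
\sum_{k=K}^{K+1}\sum_{l=1}^d(1-\chi\cos kv_l)\ge\frac12\sum_{l=1}^d(1-\chi\cos v_l)\ge c(d),
\]
so the error is absorbed for $K$ large. We now fix $K$. If $|y|<2\eta_j$, the pair is far and $|\cB^j|\lesssim e_j(x)\le\eta_j^{-\alpha}\lesssim E$.

The remaining $x\in\mathcal A_j$ have $r\approx\eta_j$ or $r\approx\rho_j$, and so $e_j(r)\lesssim r^{-\alpha}$. For them $|\cB^j|+e_j(x)\lesssim E$ on far pairs, and $|\cB^j|\lesssim E$ on near pairs by Taylor's formula. This proves \eqref{one}.

\emph{Step 2: some scale pays for $H$.} We show that for every far pair either $H\lesssim E$, or there is $j$ with $x\in\mathcal A_j$, $|y|\ge\rho_j$ and $H\lesssim e_j(x)$.

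If $|y|\le r$, then $H\le\Theta(y)\lesssim E$. So let $R=|y|>r$. The value $\Psi(S(r),Z(R))$ does not depend on $R$ as long as $Z(R)^{q-1}\le S(r)$, and $S(r)\lesssim Z(r)^{q-1}$. Decreasing $R$ within $[r,|y|]$, we may therefore assume $S(r)\lesssim Z(R)^{q-1}$. Let $j$ be the first index with $\rho_j\le R$. Then $\rho_j\gtrsim Rr^{\delta/(2s)}$, and \eqref{W2} gives
\[
H\lesssim r^{\delta/2-d}\rho_j^s\le r^{-\ell}\rho_j^s\le\rho_j^{-\alpha}(\rho_j/r)^\ell .
\]
Moreover
\[
H\le S(r)^{q'}\lesssim S(r)W_j\lesssim W_j^q\lesssim\eta_j^{-\alpha}.
\]
Thus $H\lesssim e_j(r)$. If $r>\rho_j$ or $r<\eta_j$, the same two displays give $H\lesssim r^{-\alpha}\lesssim E$.

\emph{Step 3: finitely many components.} Given $P$ large, choose $M$ with $2\rho_{j+M}\le\eta_j^P$ for all $j$. Add up the $(u^j,\sigma^j)$ within each residue class modulo $M$, and place the $M$ sums in different components. Within a class the supports of the pairs $(z^j,\sigma^j)$ are disjoint, so we get a block satisfying \eqref{std}. Its kernel is $\sum_j\cB^j$ minus at most one term $\sigma^i(x)\cdot z^j(y)$, $i\ne j$, for each class. Such a term occurs only for far pairs.

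If $i>j$, then $x\in\mathcal A_i$ and $|y|\ge\rho_i$, and the term is $O(e_i(x)W_j/W_i)$. By \eqref{W1}, $W_j/W_i$ is small for $P$ large, so the term is absorbed by the positive part of \eqref{one} for the index $i$. If $i<j$, then $|y|\le\eta_i^P$ and the term is
\[
\lesssim S(x)Z(y)\lesssim\eta_i^{-d}|y|^{-a}\le|y|^{-a-d/P}\lesssim E
\]
for $P$ large. Together with \eqref{one} and Step 2, this proves the properties of Block 5.

\subsection{Conclusion}
Place the blocks in different components, omitting Block 4 in Case A. Multiply $(\sigma,f)$ by $\varepsilon$ in Blocks 4 and 5, and by $\varepsilon^2$ in Block 3. For small $\varepsilon$ the resulting block $(u,\sigma,f)$ satisfies
\[
\cB=\cB_1+\varepsilon(\cB_4+\cB_5)+\varepsilon^2\cB_3\gtrsim E+H+\mathbf 1_{\rm near}\cB_4\gtrsim\cD .
\]
By Block 2, $\jp z\approx Z$ and $\jp z\le\lambda(z)$ for a linear $\lambda$. Lemma~\ref{Lext} gives a $(p,q)$-integrand with $F(Du)=f$ and $DF(Du)=\sigma$ on $\Omega_0$.

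Since $|Du|^p+|f|\lesssim r^{-\alpha}$ and the axis has codimension $d\ge2$, we have $u\in W^{1,p}(\Omega)$ and $F(Du)\in L^1(\Omega)$. If $a<1$, then $u$ is bounded. The equation $\dv\sigma=0$ holds across the axis. For Blocks 1 and 3 this follows with a cut-off in $r$, because $\sigma\in L^1$, $|\sigma'|\lesssim r^{-\alpha}$ and $\alpha<d-1$. The stresses of Blocks 4 and 5 are sums of divergence-free fields, and the sums converge in $L^1$ since $S\in L^1$.

Let $v=u+\varphi$ with $\varphi\in W^{1,1}$ supported in $\Omega'\Subset\Omega$, and denote mollification by a subscript $\epsilon$. Convexity and $\dv\sigma=0$ give
\[
\int_{\Omega'}F(Dv_\epsilon)\ge\int_{\Omega'}F(Du)+\int_{\Omega'}\sigma\cdot(Du_\epsilon-Du).
\]
A bound by a radial function of slope less than $d$ is preserved under mollification, up to a constant. Applying this block by block, the last integrand is $O(r^{-\alpha}+SZ)=O(r^{-\alpha-1})$, which is integrable as $s>1$. So the last integral tends to $0$. By Jensen's inequality the upper limit of the left side is at most $\int_{\Omega'}F(Dv)$. Hence $u$ is a local minimizer.

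Finally, $|DV(Du)|^2\gtrsim Z^{p-2}|D^2u|^2$ on $\Omega_0$. In Case A, Block 1 makes this $\gtrsim r^{-\alpha-2}=r^{s-2-d}$, which is not integrable near any point of the axis. In Case B, each $\varphi_j$ with $j$ large contributes $\gtrsim r_j^dZ_j^ph_j^{-2}=r_j^dZ_j^q=1$ per unit length of the axis. In both cases \eqref{HD} fails. \qed

\section{Proof of Corollary~\ref{C}}\label{S6}

The failure for $q>q^*$ is Theorem~\ref{T3}. The class of $(p,q)$-integrands grows with $q$, so for i) it suffices to check \eqref{gap} for $q$ slightly below $q^*$. Only its second inequality is in question. Put $q=q^*$ and $s=\sqrt{d(q-2)/(q-1)}$. Since $q_2\ge p\frac{n-1}{n-3}$, we have $q\ge1+n^2/(n-2)^2$. That is, $s\ge\frac{2d}{d+1}$, with equality if $p=2$.

If $s>2$, then the first formula for $\Gamma$ is in force near $q^*$, and the inequality to be checked says that the exponent is less than $q_2$. This covers $p\ge4$, $n\ge6$, where $(n-5)q^*>2(n-3)$.

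Let $s\le2$, so that $\Gamma=(q-1)(d-s)^2/d$. With $c=(d-1)^2/(d+1)^2$, the inequality $q\le q_1$ reads $p-1\ge c(q-1)$. Hence
\[
g\Gamma\le\frac{4(q-1)^2(d-s)^2}{(d+1)^2},\qquad p(q+p-2)\ge(q-1)^2(1+c)\Big(1+c-\frac{s^2}d\Big).
\]
By continuity it is enough to have
\[
\Pi(s):=(d^2+1)\Big(1+c-\frac{s^2}d\Big)-2(d-s)^2>0 .
\]
Now $\Pi(\frac{2d}{d+1})=2c>0$, which settles $p=2$. Moreover $\Pi$ is concave, and $\Pi(2)=\frac{8d^2}{(d+1)^2}-6-\frac4d>0$ for $d\ge9$. This settles $n\ge10$.

For ii), suppose $q(q-p)>2(q+p-2)$. Then $q>p+2$, and $q>p+3$ if $p\ge7$. In both cases of ii), the dimension $n=\lceil p\rceil+3$ satisfies $p+3\le n<q+1$, and Theorem~\ref{T3} gives a bounded counterexample. \qed

\begin{thebibliography}{99}

\bibitem{ALM} D.~Azagra, E.~Le Gruyer, C.~Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. 274 (2018).

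\bibitem{BGS} L.~Beck, F.~Gmeineder, M.~Sch\"affner, \emph{Non-uniformly elliptic variational problems on BV}, arXiv:2601.23195.

\bibitem{BS} P.~Bella, M.~Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020).

\bibitem{BB} H.~Brezis, F.~E.~Browder, \emph{Nonlinear integral equations and systems of Hammerstein type}, Adv. Math. 18 (1975).

\bibitem{BCSV} M.~Bul\'\i\v cek, G.~Cupini, B.~Stroffolini, A.~Verde, \emph{Existence and regularity results for weak solutions to $(p,q)$-elliptic systems in divergence form}, arXiv:1611.03549.

\bibitem{CKP1} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, \emph{Higher differentiability of minimizers of convex variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 395--411.

\bibitem{CKP2} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, \emph{Regularity of minimizers of autonomous convex variational integrals}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 1065--1089.

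\bibitem{DKK} C.~De Filippis, L.~Koch, J.~Kristensen, \emph{Quantified Legendreness and the regularity of minima}, arXiv:2312.14659.

\bibitem{ELM} L.~Esposito, F.~Leonetti, G.~Mingione, \emph{Higher integrability for minimizers of integral functionals with $(p,q)$ growth}, J. Differential Equations 157 (1999).

\bibitem{Gia} M.~Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987).

\bibitem{Giu} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Gm} F.~Gmeineder, \emph{The sharp ellipticity threshold for $W^{1,1}$-regularity}, arXiv:2609.29826.

\bibitem{Mar} P.~Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991).

\bibitem{MS} C.~Mooney, O.~Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. 221 (2016).

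\bibitem{Sch} M.~Sch\"affner, \emph{Higher integrability for variational integrals with non-standard growth}, Calc. Var. Partial Differential Equations 60 (2021), Paper No.~77.

\bibitem{SY} V.~\v Sver\'ak, X.~Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002).

\end{thebibliography}

\end{document}
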